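\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ev}{Ev}
\DeclareMathOperator{\rank}{rank}

\title{Two-Sided Product Expanding Codes over Every Finite Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two-sided product expansion is the property required of the local codes in constructions of quantum locally testable codes from cubical complexes. For three or more component codes, it has been known only over fields that grow with the block length $n$. For $D$ random codes, Kalachev and Panteleev (FOCS, 2025) and Chattopadhyay, Ringach, and Spooner (2026) use fields of size about $2^{n^D}$.

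We remove the growth of the field. For every $D$, every finite field including $\F_2$, every large $n$, and all dimensions with rates bounded away from zero and one, we construct in polynomial time $D$ codes with constant two-sided product expansion. We also show that uniformly random codes have this property with high probability over every finite field of size at least $2^{\delta n^{D-1}}$, for any fixed $D\ge2$ and $\delta>0$.

Both results follow from a criterion for algebraic-geometry codes: product expansion holds once every sparse set of grid points has rank proportional to its size with respect to functions of low degree. We verify the criterion for curves of growing genus whose fields of definition have distinct but comparable sizes.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many constructions of quantum codes place a few classical codes along the directions of a product or of a cubical complex \cite{DHLV23,DLV24,GG24,GJ26,CHLT26}. Their distance and soundness depend on how much codewords in different directions can cancel each other. Since a quantum code has two kinds of checks, this cancellation has to be controlled both for the classical codes and for their duals.

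\paragraph{Product expansion}
Let $\cC_i\subseteq\F^{\Sigma_i}$, $i\in[D]$, be linear codes, and let $\Sigma=\Sigma_1\times\dots\times\Sigma_D$. A \emph{line-codeword} is a word of $\F^\Sigma$ that equals a codeword of $\cC_i$ on one line in direction $i$ and vanishes elsewhere. The span of the line-codewords is written $\cC_1\boxplus\dots\boxplus\cC_D$. It is the dual of $\cC_1^\perp\otimes\dots\otimes\cC_D^\perp$. We write $|c|$ for Hamming weight.

\begin{definition}[Product expansion \cite{KP22}]
The tuple $(\cC_i)_i$ is \emph{$\nu$-product expanding} if every $c\in\cC_1\boxplus\dots\boxplus\cC_D$ is a sum of line-codewords whose lines have total length at most $|c|/\nu$. It is \emph{two-sided} $\nu$-product expanding if the same holds for $(\cC_i^\perp)_i$ as well.
\end{definition}

We will obtain slightly more. Call a tuple \emph{fully $\nu$-expanding} if each nonempty subtuple is $\nu$-product expanding and stays so when any of its members are replaced by their duals.

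Two random codes are two-sided product expanding over any fixed finite field \cite{KP22,DHLV23}. For general $D$, Kalachev and Panteleev \cite{KP25} proved this over binary extension fields of size about $2^{n^D}$, using good locally testable codes. Chattopadhyay, Ringach, and Spooner found an analytic proof for prime fields.

\begin{theorem}[\cite{CRS26}]\label{thm:crs}
Given $D$ and $0<\rho<1/2$, there is $\nu>0$ with the following property. For large $n$ and $k_1,\dots,k_D\in[\rho n,(1-\rho)n]$, some prime $p=O(2^{n^D}n^D\log n)$ makes independent uniformly random codes of dimensions $k_i$ in $\F_p^n$ two-sided $\nu$-product expanding, except with probability $1/\log(n+1)$.
\end{theorem}

\subsection{Motivation}

A large field is tolerable when the component codes have constant length. It is a real cost when their length grows, as in homological products \cite{GG24}. Writing the symbols of $\F_{2^e}$ in binary does not solve the problem, because the resulting bound on $\nu$ deteriorates with $e$.

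\paragraph{Two-sided results over growing fields}
Li, Li, and Liu \cite{LLL26} obtained two-sided expansion for Reed--Solomon codes with random evaluation points in very large fields. Gay and Jeronimo \cite{GJ26} and Chen, Huang, Liu, and Tang \cite{CHLT26} obtained it for explicit Reed--Solomon codes on norm-one groups of unequal sizes. A Reed--Solomon code always needs a field about as large as its length.

\paragraph{One-sided results over fixed fields}
Tuples of good locally testable codes are product expanding \cite{KP25}, but their duals have bounded distance. The closest work to ours is that of Ding and Hsieh \cite{DH26}. They prove product expansion for three copies of a low-rate algebraic-geometry code, over any non-prime field of order at least $512$. The duals of their triples do not expand, and they leave open both two-sided expansion and the case $D\ge4$. To our knowledge, even the existence of two-sided product expanding tuples over some fixed field was open for every $D\geq3$.

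\subsection{Our results}

Our main theorem replaces the field in the existence statement of Theorem~\ref{thm:crs} by any finite field.

\begin{theorem}\label{thm:main}
Fix a prime $p$, an integer $D\ge1$, and $0<\rho<1/2$. There are $\nu>0$ and $n_0$ such that for every $n\ge n_0$ one can compute, in deterministic time $\mathrm{poly}(n)$, codes
\[
\cU_i\subseteq\cV_i\subseteq\F_p^n,\qquad \dim\cU_i\le\rho n,\qquad\dim\cV_i\ge(1-\rho)n\qquad(i\in[D])
\]
with the following property. For every field $\F$ of characteristic $p$, every tuple of $\F$-linear codes with $\cU_i\otimes\F\subseteq\cC_i\subseteq\cV_i\otimes\F$ is fully $\nu$-expanding.

In particular, for all integers $k_1,\dots,k_D\in[\rho n,(1-\rho)n]$ there are explicit two-sided $\nu$-product expanding codes $\cC_i\subseteq\F_p^n$ of dimensions $k_i$.
\end{theorem}

The same method strengthens Theorem~\ref{thm:crs} in its own random model. The field is smaller and its characteristic is arbitrary.

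\begin{theorem}\label{thm:random}
Fix $D\ge2$, $0<\rho<1/2$, and $\delta>0$. There are $\nu>0$ and $n_0$ such that, for all $n\ge n_0$, all integers $k_1,\dots,k_D\in[\rho n,(1-\rho)n]$, and every prime power $q\ge2^{\delta n^{D-1}}$, independent uniformly random codes $\cC_i\subseteq\F_q^n$ of dimensions $k_i$ are fully $\nu$-expanding with probability at least $1-q^{-\rho n/8}$.
\end{theorem}

The constant in Theorem~\ref{thm:main} depends on $p$, and our bound on $1/\nu$ is of tower type in $D$. We do not prove the conjecture of \cite{KP22} that \emph{uniformly random} codes expand over a fixed field.

\paragraph{Organization.}
Section~\ref{sec:overview} outlines the proof and Section~\ref{sec:prelim} collects preliminaries. Sections~\ref{sec:main} and~\ref{sec:random} deduce the two theorems from an extension criterion and a rank bound. These are proved in Sections~\ref{sec:extend} and~\ref{sec:rank}. Section~\ref{sec:open} lists open questions.

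\section{Proof Overview}\label{sec:overview}

As in \cite{KP25,CRS26}, the task is to show that locally valid assignments on $\eps$-closed sets extend to tensor codewords. Our codes come from curves $X_1,\dots,X_D$, so, as in \cite{DH26}, this is a question about extending sections of a line bundle on $X=X_1\times\dots\times X_D$. There are four steps.

\begin{enumerate}
\item \emph{Sparse sets have large rank.} We define the curves over fields of different sizes. The product $\Phi$ of their Frobenius maps fixes the grid, but its only periodic subvarieties are axis-parallel. Consider the common zeros of the low-degree sections that vanish on a sparse set $S$. Roughly, any component that is not axis-parallel comes with many $\Phi$-translates carrying the same grid points. If such components held much of $S$, then keeping one translate of each would exhibit a subset with a smaller ratio of rank to size. This cannot happen when $S$ minimizes that ratio.

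\item \emph{Large rank gives separation.} By Edmonds' theorem, a sparse set is a union of boundedly many independent sets. Multiplying one section for each part separates the set from any other point of $X$.

\item \emph{Separation gives extension.} An $\eps$-closed set is a union of planes with sparse anchor sets. The separating sections act as a partition of unity. They reduce the extension problem to the planes through one point, where it is easy.

\item \emph{Descent.} The losses above depend only on $D$ and the \emph{ratios} of the field sizes. We can therefore take fields of large constant size, over which curves have genus a small fraction of their number of points. Passing to $\F_p$ then costs a constant factor.
\end{enumerate}

For Theorem~\ref{thm:random} we replace Step~1 by a short hashing argument and use the resulting codes as witnesses for the Schwartz--Zippel lemma.

\paragraph{Sources of the ideas}
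The use of unequal Frobenius powers comes from the Reed--Solomon results of \cite{GJ26,CHLT26}. Gay and Jeronimo also follow the route from an incidence bound, through interpolation at anchors, to extension from unions of flats. What we add is a proof of these steps, through ranks, whose constants do not depend on the genus. The comparison of a variety with its translates is in the spirit of Amoroso and Viada \cite{AV09}. Lemma~\ref{lem:isolated} is a variant of an interpolation theorem of Chardin and Philippon \cite{CP99}. Matroid partition was applied to interpolation by Nagel and Trok \cite{NT16}. In Section~\ref{sec:random}, the polynomial certificates follow \cite{KP25,CRS26}, and spending slack in the rate on repeated trials follows Guo and Zhang \cite{GZ23}.

\section{Preliminaries}\label{sec:prelim}

The definitions and lemmas in the first two subsections are, up to small changes, from \cite{KP25,CRS26}. We include proofs because we need unequal lengths and arbitrary fields.

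\subsection{Planes and sparse sets}

Let $n_i=|\Sigma_i|\ge2$ and $0<\eps<1$. For $I\subseteq[D]$ put $\Sigma_I=\prod_{i\in I}\Sigma_i$. The \emph{$I$-plane} with \emph{anchor} $a\in\Sigma_{I^c}$ is $\Sigma_I\times\{a\}$. A set is \emph{$\eps$-closed} if every line in direction $i$ either lies in it or meets it in at most $\eps n_i$ points. It is \emph{$\eps$-sparse} if the second alternative always holds.

For $M\subseteq\Sigma$ and $I\subsetneq[D]$, let $M^I\subseteq\Sigma_{I^c}$ be the set of anchors of $I$-planes contained in $M$. Let $S_I(M)\subseteq M^I$ consist of the anchors of those that are maximal among all planes in $M$. Put $\kappa(\eps)=(1+2^D/\eps)^D$.

\begin{lemma}\label{lem:comb}
\textup{(a)} An $\eps$-sparse set meets an $I$-plane with $I\ne\emptyset$ in at most $\eps|\Sigma_I|$ points.

\textup{(b)} If $M$ is $\eps$-closed, then $M^I$ is $\eps$-closed and $S_I(M)$ is $\eps$-sparse.

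\textup{(c)} Every $S\subseteq\Sigma$ lies in an $\eps$-closed set of size at most $\kappa(\eps)|S|$.
\end{lemma}
\begin{proof}
(a) Partition the plane into parallel lines.

(b) The set $M^I$ is an intersection of slices of $M$, so it is $\eps$-closed. A line in direction $j$ with more than $\eps n_j$ points of $S_I(M)$ would therefore lie in $M^I$, contradicting maximality.

(c) Let $\theta=\eps/2^D$. Call an $I$-plane heavy if $S$ has density at least $\theta^{|I|}$ in it, and let $M$ be the union of the heavy planes. Then $S\subseteq M$ and $|M|\le\sum_I\theta^{-|I|}|S|=\kappa(\eps)|S|$. Suppose a line $\ell\not\subseteq M$ in direction $j$ has more than $\eps n_j$ points of $M$. Each lies in a heavy $I$-plane with $j\notin I$, and one $I$ serves for more than $\theta n_j$ of them. Then the $(I\cup\{j\})$-plane containing $\ell$ is heavy, a contradiction.
\end{proof}

\subsection{Inner-generated sets and good tuples}

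A set $M$ is \emph{inner-generated} for $(\cC_i)_i$ if every word of $\cC_1\boxplus\dots\boxplus\cC_D$ supported on $M$ is a sum of line-codewords on lines contained in $M$. Taking annihilators in $\F^M$ gives an equivalent condition, \emph{extendability}: if $x\in\F^M$ restricts to a word of $\cC_i^\perp$ on every line of $M$ in direction $i$, for all $i$, then $x$ extends to a word of $\bigotimes_i\cC_i^\perp$. These conditions are equalities of subspaces, so extending the field does not affect them.

We say that $M$ is \emph{hereditarily} inner-generated if $M^I$ is inner-generated for $(\cC_i)_{i\notin I}$ for every $I\subsetneq[D]$. A tuple is \emph{$\eps$-good} if, for every nonempty subtuple, all $\eps$-closed sets are inner-generated. Equivalently, all $\eps$-closed subsets of $\Sigma$ are hereditarily inner-generated. One direction is Lemma~\ref{lem:comb}(b), and the other follows by considering the sets $\Sigma_I\times M'$.

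\begin{lemma}\label{lem:good}
\textup{(a)} Every nonempty subtuple of an $\eps$-good tuple is $1/(D\kappa(\eps))$-product expanding.

\textup{(b)} If every nonempty subtuple is $\nu$-product expanding, where $\nu\le1$, then the tuple is $\nu/2$-good.

\textup{(c)} A hereditarily inner-generated set remains so when the codes are replaced by subcodes.

\textup{(d)} Puncturing an $\eps$-good tuple in at most $\eps n_i/2$ coordinates of each $\cC_i$ gives an $\eps/2$-good tuple.
\end{lemma}
\begin{proof}
(a) Apply Lemma~\ref{lem:comb}(c) to the support of a word. The lines in the resulting set $M$ have total length at most $D|M|$.

(b) Fix a subtuple, a $\nu/2$-closed set $M$, and a word $c$ of the sum code supported on $M$. Consider all decompositions into line-codewords of all words $c'$ that differ from $c$ by line-codewords inside $M$. Choose one of least total length $\Lambda$. None of its lines lies in $M$, and $c'$ is supported on $M$, so $|c'|\le\nu\Lambda/2$. Expansion gives a decomposition of $c'$ of length at most $\Lambda/2$. Hence $\Lambda=0$.

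(c) By symmetry and iteration, it suffices to shrink $\cC_1$ to $\cC_1'$. The sets $M^I$ with $1\in I$ are unaffected. We treat $M$ itself, as the other sets $M^I$ are handled identically. Let $c\in\cC_1'\boxplus\cC_2\boxplus\dots\boxplus\cC_D$ be supported on $M$. Write $c=\sum_i a_i$, where $a_i$ is a sum of $\cC_i$-line-codewords inside $M$. Let $(t_\alpha)$ be a basis of a complement of $\cC_1'$ in $\cC_1$. Then
\[
a_1=a_1'+\sum_\alpha t_\alpha\otimes y_\alpha,\qquad a_1'\in\cC_1'\otimes\F^{M^{\{1\}}},\quad y_\alpha\in\F^{M^{\{1\}}}.
\]
Apply to the first tensor factor a functional that is $1$ on $t_\alpha$ and kills $\cC_1'$ and the other $t_\beta$. This sends $c,a_2,\dots,a_D$ into $\cC_2\boxplus\dots\boxplus\cC_D$, which is $0$ if $D=1$. So $y_\alpha$ lies in that code, and is a sum of line-codewords inside $M^{\{1\}}$. Thus $t_\alpha\otimes y_\alpha$ is a sum of line-codewords inside $M$ in directions other than $1$.

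(d) Fix a subtuple. Let $\Sigma'\subseteq\Sigma$ be its punctured grid and let $M\subseteq\Sigma'$ be $\eps/2$-closed. Then $\widetilde M=M\cup(\Sigma\setminus\Sigma')$ is $\eps$-closed. A word of the punctured sum code supported on $M$ lifts to a word of the original sum code supported on $\widetilde M$. Decompose the lift inside $\widetilde M$ and restrict to $\Sigma'$.
\end{proof}

\subsection{Curves and their products}\label{sec:setup}

Curves are smooth, projective, and geometrically irreducible. Given a curve of genus $g$, a set of $n$ rational points, and a line bundle $A$ with trivialized fibers at these points, let $\Ev(A)$ be the code obtained by evaluating $H^0(A)$. We use the following standard facts \cite{Har77,Sti09}.
\begin{itemize}
\item If $\deg A\ge2g-1$ then $H^1(A)=0$. If $\deg A\ge2g+1$ then $A$ is very ample.
\item If $0\le\deg A<n$ then evaluation is injective and $\dim\Ev(A)\le\deg A+1$.
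\item $\Ev(A)^\perp=\Ev(A')$ for a line bundle $A'$ of degree $2g-2+n-\deg A$.
\end{itemize}

\paragraph{Setup}
Let $K$ be algebraically closed. For $i\in[D]$, let $X_i$ be a curve of genus $g_i$ over $K$, let $\Sigma_i\subseteq X_i(K)$ have $n_i$ points, and let $L_i$ be a line bundle of degree $d_i\ge2g_i+1$. Put $X_I=\prod_{i\in I}X_i$, $X=X_{[D]}$, and $L=L_1\boxtimes\dots\boxtimes L_D$. For $Y\subseteq X(K)$ define
\[
h_Y(s)=\text{the codimension in $H^0(X,L^s)$ of the sections vanishing on $Y$}.
\]
On subsets of $\Sigma$, the map $Y\mapsto h_Y(s)$ is the rank function of a matroid. A \emph{flat} is a subvariety $X_I\times\{a\}$ with $a\in X_{I^c}(K)$. In particular, points are flats. A sheaf is \emph{acyclic} if its higher cohomology vanishes. By the K\"unneth formula, a box product of line bundles of degrees at least $2g_i-1$ is acyclic.

Degrees of subvarieties are taken with respect to the very ample bundle $L$. An irreducible projective variety of dimension $w$ and degree $e$ spans a projective space of dimension at most $e+w-1$. Applying this to the embedding by $L^2$ gives, for irreducible $W\subseteq X$ of dimension $w$,
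\begin{equation}\label{eq:span}
h_W(2)\le2^w\deg W+w\le(2^D+D)\deg W.
\end{equation}

\section{Two-Sided Product Expansion Over Every Finite Field}\label{sec:main}

We derive Theorem~\ref{thm:main} from two propositions, both in the setup of Section~\ref{sec:setup}. The first is the extension criterion, proved in Section~\ref{sec:extend}.

\begin{proposition}\label{prop:extend}
Let $t$ be a positive integer. Suppose that every $\eps$-sparse $S\subseteq\Sigma$ satisfies $|S|\le t\,h_S(2)$, and that the same holds in each subproduct $X_J$ with $J\ne\emptyset$. Put $R=6\cdot2^DDt$. If $A_i$ are line bundles with $Rd_i\le\deg A_i<n_i$, then $(\Ev(A_i)^\perp)_i$ is $\eps$-good.
\end{proposition}

The second is the rank bound, proved in Section~\ref{sec:rank}. For an integer $\lambda\geq1$, call the pairs $(X_i,\Sigma_i)$ \emph{$\lambda$-staggered} if $K=\overline{\F}_p$, each $X_i$ is defined over a field $\F_{q_i}\subseteq K$ with $\Sigma_i\subseteq X_i(\F_{q_i})$, and the $q_i$ are pairwise distinct with $\max q_i\le\lambda\min q_i$.

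\begin{proposition}\label{prop:rank}
There is an integer $t(D,\lambda)$, depending only on $D$ and $\lambda$, with the following property. Let $(X_i,\Sigma_i)$ be $\lambda$-staggered, let $L_i$ be defined over $\F_{q_i}$, and suppose $d_i\ge\eta n_i$ for all $i$, where $0<\eta<1$. Then every $\eta^D$-sparse $S\subseteq\Sigma$ satisfies $|S|\le t(D,\lambda)\,h_S(2)$.
\end{proposition}

\subsection{Algebraic-geometry codes}

\begin{theorem}\label{thm:ag}
For all $D$, $\lambda$, and $0<\gamma<1$ there is $\eta\in(0,\gamma/2]$ such that the following holds. Let $(X_i,\Sigma_i)$ be $\lambda$-staggered with $g_i+1\le\eta n_i$, and let $\gamma n_i\le\deg A_i<n_i$. Then $(\Ev(A_i)^\perp)_i$ is $\eta^D$-good.
\end{theorem}
\begin{proof}
Put $t=\max_{D'\le D}t(D',\lambda)$, $R=6\cdot2^DDt$, and $\eta=\gamma/(2R)$. Let $d_i=\lfloor2\eta n_i\rfloor$ and $L_i=\cO(d_iP_i)$ for some $P_i\in\Sigma_i$. Since $\eta n_i\ge g_i+1$, we have $d_i\ge2g_i+1$ and $d_i\ge\eta n_i$. Also $Rd_i\le\gamma n_i$. Apply Proposition~\ref{prop:rank} to every subproduct, and then Proposition~\ref{prop:extend}.
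\end{proof}

To reach every block length we refine the Garcia--Stichtenoth tower into steps of degree $p$.

\begin{lemma}\label{lem:curves}
Fix a power $r>1$ of $p$. For every $m\ge r^2$ there is a curve over $\F_{r^2}$ of genus at most $pm/(r-1)$ with distinct rational points $P_1,\dots,P_m,\infty$. The codes $\Ev(\cO(b\infty))$ on $P_1,\dots,P_m$, for $0\le b<m$, can be computed in time $\mathrm{poly}(m)$.
\end{lemma}
\begin{proof}
Let $T_j=\F_{r^2}(x_1,\dots,x_j)$, where $x_{i+1}^r+x_{i+1}=x_i^r/(x_i^{r-1}+1)$. By \cite{GS96}, the extension $T_j/T_{j-1}$ is Galois of degree $r$, with group acting by translations of $x_j$, and $g(T_j)<r^j$. Moreover, the pole of $x_1$ is totally ramified in $T_j$, and $r^2-r$ rational places of $T_1$ split completely. By \cite{SAKSD01}, the one-point codes of $T_j$ on the split places can be computed in polynomial time.

Let $a\ge1$ be least with $(r^2-r)p^a\ge m$. Choose $j$ with $r^{j-2}<p^a\le r^{j-1}$, and a subgroup $G\le\mathrm{Gal}(T_j/T_{j-1})$ of order $r^{j-1}/p^a$. Its fixed field $E$ has degree $p^a$ over $T_1$, so it has at least $m$ rational places besides $\infty$. The Hurwitz formula gives $g(E)-1\le(g(T_j)-1)/|G|<rp^a$. Thus $g(E)\le rp^a<pm/(r-1)$.

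To compute the code, start with the code of $T_j$ of pole order $b|G|$. Its length is $O(m)$ and exceeds $b|G|$, so evaluation is injective. The words that are constant on $G$-orbits are therefore exactly the evaluations of functions in $E$ with pole order at most $b$. Keep one coordinate from each of $m$ orbits.
\end{proof}

\subsection{From extension fields to the prime field}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda=p^{2(D-1)}$ and $\gamma=\rho/4$. Take $\eta$ from Theorem~\ref{thm:ag} and put $\eps=\eta^D$. Then fix $e\ge1$ with $p/(p^e-1)\le\eta/2$, and set
\[
e_i=2(e+i),\qquad q_i=p^{e_i},\qquad n_i=\lceil n/e_i\rceil .
\]
The $q_i$ are distinct constants whose ratios are at most $\lambda$. We assume throughout that $n$ is large.

\paragraph{Step 1: Nested codes over $\F_{q_i}$.}
Lemma~\ref{lem:curves} gives a curve $X_i$ over $\F_{q_i}$ with $n_i$ evaluation points and $g_i+1\le\eta n_i$. With $m_i=\lceil\gamma n_i\rceil$, let
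\[
\cU_i^0=\Ev(\cO(m_i\infty))\ \subseteq\ \cV_i^0=\Ev(\cO((n_i-m_i-2)\infty)).
\]
The codes $\cU_i^0$ and $(\cV_i^0)^\perp$ are evaluation codes of degrees $m_i$ and $m_i+2g_i$. Both degrees lie in $[\gamma n_i,2\gamma n_i-1]$, so both dimensions are at most $2\gamma n_i$.

For each $i$ choose $\cE_i\in\{\cV_i^0,(\cU_i^0)^\perp\}$ arbitrarily. For an embedding $\tau:\F_{q_i}\to K=\overline{\F}_p$, let $\cE_i^\tau$ be the $K$-span of $\tau(\cE_i)$. Its dual is an evaluation code, of the same degree as before, on the conjugate curve $X_i^\tau$. That curve has genus $g_i$, is defined over $\F_{q_i}$, and has $\F_{q_i}$-rational evaluation points. By Theorem~\ref{thm:ag}, the tuple $(\cE_i^{\tau_i})_i$ is $\eps$-good for all $\tau_1,\dots,\tau_D$.

\paragraph{Step 2: Expanding the symbols.}
Write each symbol in a fixed $\F_p$-basis of $\F_{q_i}$. This gives $\widehat\cU_i\subseteq\widehat\cV_i\subseteq\F_p^{\Sigma_i\times[e_i]}$. The code $\widehat\cU_i^\perp$ is the expansion of $(\cU_i^0)^\perp$ in the trace-dual basis. Let $\widehat\cE_i\in\{\widehat\cV_i,\widehat\cU_i^\perp\}$ correspond to $\cE_i$. Since $\F_{q_i}\otimes_{\F_p}K\cong\prod_\tau K$, an invertible change of coordinates within each block $\{a\}\times[e_i]$ identifies $\widehat\cE_i\otimes K$ with $\bigoplus_\tau\cE_i^\tau$.

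Let $M\subseteq\Sigma$ be $\eps$-closed, and let $\widehat M$ be its preimage in the fine grid $\prod_i(\Sigma_i\times[e_i])$. The changes of coordinates preserve the space of words supported on $\widehat M$. They also identify the spans of the line-codewords above each line of $\Sigma$. In the new coordinates, the sum code is the direct sum over $(\tau_i)_i$ of the codes $\cE_1^{\tau_1}\boxplus\dots\boxplus\cE_D^{\tau_D}$. By Step~1, $\widehat M$ is inner-generated for $(\widehat\cE_i)_i$ over $K$, and hence over $\F_p$.

Given $c\in\widehat\cE_1\boxplus\dots\boxplus\widehat\cE_D$, project its support to $\Sigma$ and apply Lemma~\ref{lem:comb}(c). This gives an $\eps$-closed $M$ such that $\widehat M$ contains the support of $c$ and $|\widehat M|\le e_1\cdots e_D\,\kappa(\eps)|c|$. Hence $(\widehat\cE_i)_i$ is $\nu_1$-product expanding, where $\nu_1=1/(De_1\cdots e_D\,\kappa(\eps))$. The same argument applies to subtuples, so the tuple is $\nu_1/2$-good by Lemma~\ref{lem:good}(b).

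\paragraph{Step 3: Adjusting lengths and dimensions.}
Puncture $\widehat\cU_i\subseteq\widehat\cV_i$ in the same $e_in_i-n<e_i$ coordinates, obtaining $\cU_i\subseteq\cV_i\subseteq\F_p^n$. Both $\dim\cU_i$ and $n-\dim\cV_i$ are at most $2\gamma e_in_i\le\rho n$. By Lemma~\ref{lem:good}(d), the tuple of punctured codes $\widehat\cE_i$ is $\nu_1/4$-good, and it stays so over $\F$.

Now work over $\F$ and let $\cU_i\subseteq\cC_i\subseteq\cV_i$. Then $\cC_i$ is a subcode of the punctured $\widehat\cV_i$. Also $\cC_i^\perp\subseteq\cU_i^\perp$, which is the shortening of $\widehat\cU_i^\perp$ and hence a subcode of its puncturing. Since the choice of each $\cE_i$ was arbitrary, parts (c) and (a) of Lemma~\ref{lem:good} show that $(\cC_i)_i$ is fully $\nu$-expanding with $\nu=1/(D\kappa(\nu_1/4))$. Apart from Lemma~\ref{lem:curves}, the construction uses only linear algebra over fixed fields.
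\end{proof}

\section{Uniformly Random Codes Over Smaller Fields}\label{sec:random}

We need a witness whose constants do not depend on the characteristic, and we use Reed--Solomon codes with indeterminate evaluation points. Expansion for random evaluation points in large fields is due to \cite{LLL26}. Proposition~\ref{prop:extend} gives a short proof of the version we need.

\begin{lemma}\label{lem:generic}
There is $\eps_0=\eps_0(D,\rho)\in(0,1/2)$ such that the following holds for all $n\geq n_0(D,\rho)$ and all primes $p$. Let $m=\lfloor\rho n/2\rfloor$, and let $z_{i,a}$, for $i\in[D]$ and $a\in[n]$, be independent indeterminates over $\F_p$. Then the kernels of the $m\times n$ Vandermonde matrices $H_i^*=(z_{i,a}^{\,j})_{0\le j<m,\,a\in[n]}$ form an $\eps_0$-good tuple.
\end{lemma}
\begin{proof}
Let $R=12\cdot2^DD$, $d=\lfloor(m-1)/R\rfloor\ge\rho n/(3R)$, and $\eps_0=\frac12(1+3R/\rho)^{-D}$. Over the algebraic closure of $\F_p(z)$, take $X_i=\mathbb P^1$, $\Sigma_i=\{z_{i,a}\}_a$, $L_i=\cO(d)$, and $A_i=\cO(m-1)$. By Proposition~\ref{prop:extend} with $t=2$, it suffices to prove $h_S(2)\ge|S|/2$ for $\eps_0$-sparse $S$. The argument for subproducts is the same.

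Specialize the $z_{i,a}$ to independent uniform elements of a fixed $d$-element subset of $\overline{\F}_p$. This cannot increase the rank of the matrix that evaluates on $S$ the monomials of individual degree at most $2d$. By interpolation, the specialized rank is the number of distinct images of points of $S$. Fix $u\in S$ and $I\ne\emptyset$. At most $\eps_0n^{|I|}$ points of $S$ differ from $u$ exactly on $I$, and each has the same image as $u$ with probability $d^{-|I|}$. So $u$ shares its image with probability at most $\eps_0(1+n/d)^D\le1/2$. Some specialization therefore has at least $|S|/2$ images.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Let $p$ be the characteristic of $\F_q$ and $m=\lfloor\rho n/2\rfloor$. Choose $0<\eps\le\eps_0$ with $2^D\mathrm H(\eps)\le\delta\rho/8$, where $\mathrm H$ is the binary entropy function. An $\eps$-closed set $M\ne[n]^D$ is determined by the sets $S_I(M)$, which have density at most $\eps$. So there are at most $1+2^{2^D\mathrm H(\eps)n^D}\le2q^{\rho n/8}$ sets that are $\eps$-closed. Fix one of them, $M$.

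\paragraph{Step 1: A certificate.}
Let $H_i=[P_i\mid Q_i]$ be $m\times n$ matrices of variables, with $P_i$ square. When $\det P_i\ne0$, the kernel of $H_i$ is spanned by the columns of
\[
\begin{pmatrix}-\operatorname{adj}(P_i)Q_i\\ \det(P_i)\,\mathrm{Id}\end{pmatrix}.
\]
Let $\alpha$ be the matrix whose columns are these vectors, placed on the lines contained in $M$. Let $\beta$ consist of the columns of $\bigotimes_iH_i$ indexed by $M$. Then $\beta\alpha=0$. When all $\det P_i\neq0$, the set $M$ is inner-generated for $(\ker H_i)_i$ exactly when $\rank\alpha+\rank\beta\geq|M|$.

By Lemma~\ref{lem:generic}, there are minors of $\alpha$ and $\beta$, with sizes adding to $|M|$, that are nonzero at $H^*$. Their product has degree at most $n^{D+1}$. Multiply together these products for all the sets $M^I$, and also the $\det P_i$. For large $n$ we obtain a nonzero polynomial $f_M$ over $\F_p$ of degree at most $n^{D+2}$. Whenever $f_M(H)\ne0$, the set $M$ is hereditarily inner-generated for $(\ker H_i)_i$.

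\paragraph{Step 2: Repeated trials.}
Sample a uniform $2m\times n$ matrix $\widetilde H_i$ over $\F_q$, and then a uniform $k_i$-dimensional subspace $\cC_i$ of its kernel. This is possible because $k_i\le n-2m$. The code $\cC_i$ is uniformly distributed, since its law is $\mathrm{GL}_n(\F_q)$-invariant.

For $i=1,\dots,D$ in turn, reveal the rows of $\widetilde H_i$ one at a time. Substitute each for the next unassigned row of $H_i$, unless this makes the partially substituted $f_M$ identically zero, in which case reject the row. Move on once $H_i$ is fully assigned. Apply the Schwartz--Zippel lemma to one nonzero coefficient, viewed as a polynomial in the current row. It shows that a row is rejected with conditional probability at most $n^{D+2}/q$. To fail for a given $i$, the process must reject at least $m$ of the $2m$ rows. So it fails with probability at most
\[
D\binom{2m}{m}\left(\frac{n^{D+2}}q\right)^m\le Dq^{-3m/4},
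\]
using $q\ge2^{\delta n}$ and $n$ large. If it succeeds, then $f_M(H)\neq0$ and $\cC_i\subseteq\ker H_i$. By Lemma~\ref{lem:good}(c), $M$ is then hereditarily inner-generated for $(\cC_i)_i$.

\paragraph{Step 3: The union bound.}
The dual of a uniform code is uniform, and its dimension also lies in $[\rho n,(1-\rho)n]$. Take a union bound over all $M$ and the $2^D$ ways of dualizing. As $m\ge0.4\rho n$, the failure probability is at most $2^{D+1}Dq^{\rho n/8-0.3\rho n}\le q^{-\rho n/8}$. Lemma~\ref{lem:good}(a) gives $\nu=1/(D\kappa(\eps))$.
\end{proof}

\section{Extendability Via a Partition of Unity}\label{sec:extend}

This section proves Proposition~\ref{prop:extend}, whose hypotheses we assume throughout.

\subsection{Two ingredients}

We first turn the rank bound into exact separation. The point $v$ below need not lie on the grid.

\begin{lemma}\label{lem:separate}
If $S\subseteq\Sigma$ is $\eps$-sparse and $v\in X(K)\setminus S$, then some section of $L^{3t}$ vanishes on $S$ but not at $v$. The same holds in every subproduct.
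\end{lemma}
\begin{proof}
Edmonds' theorem \cite{Edm65} says that a matroid is a union of $t$ independent sets if every subset has size at most $t$ times its rank. Subsets of $S$ are sparse, so $S=S_1\cup\dots\cup S_t$, where the evaluation functionals of each $S_j$ on $H^0(L^2)$ are linearly independent. It suffices to separate each $S_j$ from $v$ by a section of $L^3$, and to multiply these sections.

If evaluation at $v$ is not in the span of $S_j$, a section of $L^2$ separates them. Multiply it by a section of $L$ that is nonzero at $v$. Otherwise, evaluation at $v$ has a unique expansion in $S_j$, in which some $a\in S_j$ has a nonzero coefficient. Then a section of $L^2$ vanishes on $S_j\setminus\{a\}$ and not at $v$. Multiply it by a section of the very ample bundle $L$ that vanishes at $a$ and not at $v$.
\end{proof}

Next, flats through a common point cause no cohomological obstruction. Fix $v\in X(K)$ and let $Y_I=X_I\times\{v_{I^c}\}$. For a family $\Delta$ of subsets of $[D]$ that is closed under taking subsets, possibly the empty family, let $\cI_\Delta$ be the ideal sheaf of the reduced union $\bigcup_{I\in\Delta}Y_I$.

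\begin{lemma}\label{lem:star}
If $B=B_1\boxtimes\dots\boxtimes B_D$ is a line bundle with $\deg B_i\ge2g_i$, then $\cI_\Delta\otimes B$ is acyclic.
\end{lemma}
\begin{proof}
We use downward induction on $|\Delta|$. If $[D]\in\Delta$ then $\cI_\Delta=0$. Otherwise let $I$ be a minimal set outside $\Delta$. Restriction to $Y_I\cong X_I$ gives an exact sequence
\[
0\to\cI_{\Delta\cup\{I\}}\to\cI_\Delta\to\boxtimes_{i\in I}\cO_{X_i}(-v_i)\to0 .
\]
Indeed, the image is contained in the last sheaf because all proper subsets of $I$ lie in $\Delta$. Conversely, the product over $i\in I$ of local equations for the divisors $\{x_i=v_i\}$ lies in $\cI_\Delta$, because no member of $\Delta$ contains $I$. After tensoring with $B$, the first term is acyclic by induction and the last by the K\"unneth formula.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Proposition~\ref{prop:extend}]
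The hypotheses pass to subtuples. So it suffices to extend a locally valid assignment $x$ on an $\eps$-closed set $M\subseteq\Sigma$ to a word of $\bigotimes_i\Ev(A_i)$. We may assume $\emptyset\ne M\ne\Sigma$. Put $A=A_1\boxtimes\dots\boxtimes A_D$, so that this tensor code is the evaluation of $H^0(X,A)$. Each plane $\Sigma_I\times\{a\}$ determines a flat $X_I\times\{a\}$. Let $Z$ be the reduced union of the flats of the maximal planes of $M$. For $v\in X(K)$, let $Z_v$ be the union of those that contain $v$. Its ideal is one of the sheaves $\cI_\Delta$ above.

\paragraph{Step 1: The assignment defines a section on $Z$.}
On each plane of $M$, the assignment is a tensor codeword. Since $\deg A_i<n_i$, it comes from a unique section of $A$ on the corresponding flat. Two such flats are disjoint or meet in the flat of a plane of $M$. By uniqueness, the sections agree on intersections.

We check that they glue to a regular section near each $v\in Z$. Trivialize $A$ on a product neighborhood $U=\prod_iU_i$ of $v$. The sections define a function $f$ on $Z_v\cap U$ that is regular on $Y_I\cap U$ for each $I\in\Delta$. Let $r_J:U\to Y_J\cap U$ replace the coordinates outside $J$ by those of $v$. Then
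\[
\widetilde f=\sum_{I\in\Delta}\sum_{J\subseteq I}(-1)^{|I\setminus J|}f\circ r_J
\]
is regular on $U$. Restrict it to $Y_{I_0}$ with $I_0\in\Delta$. The inner sum vanishes unless $I\subseteq I_0$, and the remaining terms add up to $f$ by M\"obius inversion. Since $Z=Z_v$ near $v$, the assignment comes from an element of $H^0(Z,A|_Z)$. It remains to prove $H^1(X,\cI_Z\otimes A)=0$.

\paragraph{Step 2: A partition of unity.}
Fix $v\in X(K)$ and $I\subsetneq[D]$. By Lemmas~\ref{lem:comb}(b) and~\ref{lem:separate}, some section of $\boxtimes_{i\notin I}L_i^{3t}$ vanishes on $S_I(M)\setminus\{v_{I^c}\}$ and not at $v_{I^c}$. Tensor it with a section of $\boxtimes_{i\in I}L_i^{3t}$ that is nonzero at $v_I$. The product of these sections over all $I$ is a section $\phi_v$ of $N=L^{3t(2^D-1)}$. It is nonzero at $v$ and vanishes on every component of $Z$ that misses $v$. Therefore
\begin{equation}\label{eq:localize}
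\phi_v\,\cI_{Z_v}\subseteq\cI_Z\otimes N.
\end{equation}
The sections $\phi_v$ have no common zero. As $\dim X=D$, there are $D+1$ linear combinations $\psi_0,\dots,\psi_D$ of them with no common zero.

\paragraph{Step 3: Vanishing.}
Put $\cF_b=\cI_Z\otimes A\otimes N^{-b}$. We show, by downward induction on $j\ge1$, that
\[
H^j(\cF_b)=0\qquad\text{for }0\le b\le2(j-1).
\]
This holds for $j>D$, so let $j\le D$. The Koszul complex of $\psi_0,\dots,\psi_D$ is an exact complex of vector bundles. It is locally split, so tensoring it with $\cF_b$ gives an exact complex
\[
0\to\cF_{b+D+1}\to\dots\to\cF_{b+2}^{\oplus\binom{D+1}2}\to\cF_{b+1}^{\oplus(D+1)}\xrightarrow{\ \psi\ }\cF_b\to0.
\]
For $i\ge1$ we have $b+i+1\le2(j+i-1)$, so $H^{j+i}(\cF_{b+i+1})=0$ by induction. Breaking the complex into short exact sequences shows that $\psi$ is surjective on $H^j$.

On the other hand, by \eqref{eq:localize}, the map $\phi_v:\cF_{b+1}\to\cF_b$ factors through $\cI_{Z_v}\otimes A\otimes N^{-b-1}$. This sheaf is acyclic by Lemma~\ref{lem:star}, because $b+1\le2D-1$ and
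\[
\deg A_i-(2D-1)\cdot3t(2^D-1)d_i\ge d_i\ge2g_i .
\]
Thus every $\phi_v$, and hence $\psi$, induces zero on $H^j$. It follows that $H^j(\cF_b)=0$. The case $j=1$, $b=0$ finishes the proof.
\end{proof}

\section{Bounding the Rank of Sparse Sets}\label{sec:rank}

This section proves Proposition~\ref{prop:rank}, whose hypotheses we assume throughout.

\paragraph{Setup}
Let $\Phi_i$ be the $q_i$-power Frobenius endomorphism of $X_i$. It is a $K$-morphism of degree $q_i$. The product $\Phi:X\to X$ is finite, is bijective on $K$-points, and fixes every point of $\Sigma$. Given $S\subseteq\Sigma$, let $B_s\subseteq X$ be the common zero set of the sections of $L^s$ that vanish on $S$. Since $L$ is globally generated, $S\subseteq B_{s+1}\subseteq B_s$.

We need three lemmas, which are proved in Section~\ref{sec:deferred}.

\begin{lemma}\label{lem:twist}
For every $s\ge1$ we have $\Phi(B_{\lambda s})\subseteq B_s$.
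\end{lemma}

\begin{lemma}\label{lem:periodic}
If $W\subseteq X$ is closed, irreducible, and not a flat, then $W,\Phi(W),\Phi^2(W),\dots$ are distinct.
\end{lemma}

\begin{lemma}\label{lem:degree}
For $s\ge2$, the degrees of the irreducible components of $B_s$ add up to at most $(D+1)(Ds)^Dh_S(2)$.
\end{lemma}

\subsection{The extremal argument}

\begin{proof}[Proof of Proposition~\ref{prop:rank}]
Put $s_0=2$ and, for $0\le j\le D$,
\[
c_j=(D+1)(Ds_j)^D,\qquad T_j=(2D+3)(2^D+D)c_j,\qquad s_{j+1}=\lambda^{T_j}s_j.
\]
We show that $t(D,\lambda)=(2D+2)c_D$ works. Choose a nonempty $\eta^D$-sparse set $S$ that maximizes $|S|/h_S(2)$, and write $h=h_S(2)\geq1$. It suffices to treat this set.

For $u\in S$, consider the local dimensions $\dim_uB_{s_j}$ for $0\le j\le D+1$. These $D+2$ numbers are nonincreasing and lie in $\{0,\dots,D\}$. Hence $\dim_uB_{s_j}=\dim_uB_{s_{j+1}}$ for some $j=j(u)\le D$. Choose a component $W_u\ni u$ of $B_{s_{j+1}}$ of this dimension. For $0\le a\le T_j$, the variety $\Phi^a(W_u)$ lies in $B_{s_j}$ by Lemma~\ref{lem:twist}. It also contains $u$ and has dimension $\dim_uB_{s_j}$. Therefore
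\begin{equation}\label{eq:components}
W_u,\ \Phi(W_u),\ \dots,\ \Phi^{T_j}(W_u)\quad\text{are irreducible components of }B_{s_j}.
\end{equation}
Sort the points of $S$ by the value of $j(u)$ and by whether $W_u$ is a flat. Let $S'$ be a largest class and let $j$ be its index, so that $|S'|\ge|S|/(2D+2)$. By Lemma~\ref{lem:degree}, the components of $B_{s_j}$ have total degree at most $c_jh$.

\paragraph{Case 1: The $W_u$ with $u\in S'$ are not flats.}
Group the components $W$ of $B_{s_j}$ according to the set $W\cap\Sigma$. Since $\Phi$ is a bijection that fixes $\Sigma$ pointwise, the components in \eqref{eq:components} belong to one group. By Lemma~\ref{lem:periodic}, that group has more than $T_j$ members. From every group with more than $T_j$ members, select a member of least degree. The selected components cover $S'$ and have total degree at most $c_jh/T_j$. By \eqref{eq:span} and the subadditivity of rank,
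\[
h_{S'}(2)\le\frac{(2^D+D)c_jh}{T_j}=\frac h{2D+3}.
\]
Then $|S'|/h_{S'}(2)>|S|/h$. As $S'$ is sparse, this contradicts the choice of $S$.

\paragraph{Case 2: The $W_u$ with $u\in S'$ are flats.}
A flat $W=X_I\times\{a\}$ with $I\ne\emptyset$ satisfies
\[
|W\cap S|\le\eta^D\prod_{i\in I}n_i\le\prod_{i\in I}d_i\le\deg W
\]
by Lemma~\ref{lem:comb}(a). The bound $|W\cap S|\le\deg W$ also holds when $W$ is a point. Thus $|S'|\le c_jh$, and $|S|\le(2D+2)c_Dh$.
\end{proof}

\subsection{Deferred proofs}\label{sec:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:twist}]
Let $f\in H^0(X,L^s)$ vanish on $S$. Write $f=\sum_\alpha c_\alpha\bigotimes_if_{i,\alpha}$, where $c_\alpha\in K$ and $f_{i,\alpha}\in H^0(X_i,L_i^s)$ is defined over $\F_{q_i}$. Let $q=\min q_i$. Under the identifications $\Phi_i^*L_i\cong L_i^{q_i}$,
\[
\Phi^*f=\sum_\alpha c_\alpha\bigotimes_if_{i,\alpha}^{q_i}=g^q,\qquad\text{where}\qquad g=\sum_\alpha c_\alpha^{1/q}\bigotimes_if_{i,\alpha}^{q_i/q}.
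\]
Here $g$ is a section of $\boxtimes_iL_i^{sq_i/q}$, and it vanishes on $S$ because $\Phi$ fixes $S$. The bundle $\boxtimes_iL_i^{s(\lambda-q_i/q)}$ is globally generated. Multiplying $g$ by its sections shows that $g$ vanishes on $B_{\lambda s}$. Hence $f$ vanishes on $\Phi(B_{\lambda s})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:periodic}]
If two iterates coincide, then $\Phi^a(W)=W$ for some $a\ge1$, because $\Phi$ is a bijection. For each $i$ such that $W\to X_i$ is nonconstant, let $z_i\in K(W)$ be the pullback of a nonconstant rational function on $X_i$. The field $K(W)$ is algebraic over the field generated by the $z_i$. Call $I$ a basis if $(z_i)_{i\in I}$ is a transcendence basis. In that case the projection $\pi_I:W\to X_I$ is dominant and generically finite. Comparing degrees in $\pi_I\circ\Phi^a|_W=(\prod_{i\in I}\Phi_i^a)\circ\pi_I$ gives
\[
\deg(\Phi^a|_W)=\prod_{i\in I}q_i^a .
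\]
Fix a basis $I$. Since $W$ is not a flat, $W\to X_j$ is nonconstant for some $j\notin I$. By the exchange property, $(I\setminus\{i\})\cup\{j\}$ is a basis for some $i\in I$. The displayed formula then gives $q_i=q_j$, a contradiction.
\end{proof}

The degree bound rests on the following interpolation statement. It allows the zero scheme to be nonreduced and to have other components of positive dimension.

\begin{lemma}\label{lem:isolated}
Let $Y$ be a set of isolated points of the common zero set of a subspace $\Lambda\subseteq H^0(X,L^s)$. Then $h_Y(Ds+1)=|Y|$.
\end{lemma}
\begin{proof}
Choose $f_1,\dots,f_D\in\Lambda$ in turn, so that $f_j$ does not vanish identically on any positive-dimensional component of $\{f_1=\dots=f_{j-1}=0\}$ that meets $Y$. This is possible because $K$ is infinite and no such component lies in the zero set of $\Lambda$. Then $\{f_1=\dots=f_D=0\}$ is the disjoint union of $Y$ and a closed set $Y'$.

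Let $\cK^\bullet$ be the Koszul complex of $f_1,\dots,f_D$, twisted so that $\cK^{-j}$ is a direct sum of copies of $L^{(D-j)s+1}$ for $0\le j\le D$. All its terms are acyclic. So $H^0(X,L^{Ds+1})$ surjects onto the hypercohomology group $\mathbb H^0(X,\cK^\bullet)$.

Cover $X$ by $U=X\setminus Y'$ and $U'=X\setminus Y$. The complex is exact on $U\cap U'$. By Mayer--Vietoris, $\mathbb H^0(X,\cK^\bullet)$ therefore surjects onto $\mathbb H^0(U,\cK^\bullet)$. On $U$ the cohomology sheaves are supported on the finite set $Y$, so
\[
\mathbb H^0(U,\cK^\bullet)=\bigoplus_{y\in Y}L^{Ds+1}\otimes\cO_{X,y}/(f_1,\dots,f_D).
\]
This surjects onto the direct sum of the fibers of $L^{Ds+1}$ at $Y$. The composite of the three surjections is evaluation on $Y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:degree}]
We first show that, for every $Y\subseteq X(K)$ and $k\ge2$,
\begin{equation}\label{eq:growth}
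h_Y(k)\le(k-1)^Dh_Y(2).
\end{equation}
Choose a two-dimensional space $V_i\subseteq H^0(L_i)$ with no common zero. For $k\ge3$ we have an exact sequence $0\to L_i^{k-2}\to V_i\otimes L_i^{k-1}\to L_i^k\to0$, and $H^1(L_i^{k-2})=0$. By induction, $H^0(L_i^k)=\mathrm{Sym}^{k-2}V_i\cdot H^0(L_i^2)$. Thus $H^0(X,L^k)$ is a sum of $(k-1)^D$ spaces of the form $f\cdot H^0(X,L^2)$, which proves \eqref{eq:growth}.

Now let $W$ be the reduced union of the $w$-dimensional components of $B_s$. By Bertini's theorem, general sections $\ell_1,\dots,\ell_w$ of the very ample bundle $L$ cut $W$ in a set $Y$ of exactly $\deg W$ distinct points. These points avoid the other components of $B_s$, which meet $W$ in dimension less than $w$. They are therefore isolated common zeros of $\ell_1^s,\dots,\ell_w^s$ and the sections defining $B_s$. By Lemma~\ref{lem:isolated} and \eqref{eq:growth},
\[
\deg W=h_Y(Ds+1)\le(Ds)^Dh_Y(2)\le(Ds)^Dh_S(2),
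\]
where the last step uses $Y\subseteq B_s\subseteq B_2$. Summing over $0\le w\le D$ proves the lemma.
\end{proof}

\section{Open Questions}\label{sec:open}

\begin{enumerate}
\item Are three or more uniformly random binary codes product expanding, as conjectured in \cite{KP22}? Lemma~\ref{lem:separate} multiplies parity checks, and we know no substitute for this operation in a random code.
\item Can the constant in Theorem~\ref{thm:main} be made independent of $p$, and can the tower-type dependence on $D$ be removed? Both arise from the scales $s_j$ in Section~\ref{sec:rank}.
\item The codes of Theorem~\ref{thm:ag} have the multiplication property of algebraic-geometry codes, and they exist over an extension of $\F_p$ of constant degree. Our descent does not retain this property. Can it be retained over $\F_2$?
\end{enumerate}

\end{document}
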